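\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumitem,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\mathsf{dist}}
\newcommand{\turn}{\mathsf{turn}}
\newcommand{\wid}{\mathsf{wd}}
\newcommand{\opt}{\mathsf{opt}}
\newcommand{\cost}{\mathsf{cost}}
\newcommand{\hub}{\mathsf{hub}}
\newcommand{\qset}{\mathcal{Q}}

\title{Tubes and Hubs: Near-Optimal Emulators for Planar Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to a subpolynomial factor in $1/\eps$, how many edges are needed to preserve the distances between $k$ terminals of an edge-weighted planar graph within a factor of $1+\eps$. We construct emulators, not necessarily planar, with $k\cdot\eps^{-1/2-o(1)}$ edges, all of whose vertices belong to the input graph. The best previous bound, due to Bhore et al., was slightly above $k/\eps$. The exponent $1/2$ is optimal, and it is the same as for points in the Euclidean plane. We obtain the same exponent for tree covers and for approximate distance labels, up to polylogarithmic factors in $k$.

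The main step replaces the $1/\eps$ portals that are usually placed on a separating shortest path by about $\eps^{-1/2}$ hubs per vertex. The hubs may lie away from the path. They are found by counting how often the distance functions of two vertices change their order along it.
\end{abstract}

\tableofcontents
\newpage

\section{Introduction}

A large network often matters only through the distances between a few of its vertices. One would then like to replace it by a much smaller graph with nearly the same distances, and run all further computation on the replacement. For planar networks, such replacements are a basic ingredient of distance oracles, dynamic algorithms and approximation schemes.

Let $G$ be a connected undirected planar graph with positive edge lengths, and let $T\subseteq V(G)$ be a set of $k$ \emph{terminals}. An edge-weighted graph $H$ with $T\subseteq V(H)$ is a \emph{$(1+\eps)$-emulator} if
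\[
\dist_G(u,v)\le \dist_H(u,v)\le (1+\eps)\cdot\dist_G(u,v)\qquad\text{for all }u,v\in T.
\]
It is a \emph{Steiner spanner} if, in addition, $V(H)\subseteq V(G)$ and every edge $(x,y)$ of $H$ has length $\dist_G(x,y)$. We measure the size of $H$ by its number of edges.

One line of work requires $H$ to be planar. For $\eps=0$, Krauthgamer, Nguyen, and Zondiner \cite{KNZ14} achieved size $O(k^4)$. Size $O(k^2)$ suffices when the terminals share a face \cite{CO20,GHP20}, and Li, Tan, and Zhang \cite{LTZ25} achieved $O(f^2k^2)$ for terminals on $f$ faces. For $\eps>0$, Chang, Krauthgamer, and Tan \cite{CKT22} achieved size $k\cdot\mathsf{poly}(\log k/\eps)$, and Chang and Conroy \cite{CC25} obtained near-linear size with minors of $G$.

When $H$ may be any graph, its size measures the complexity of the planar metric itself. For $\eps=0$, the clique on $T$ is essentially optimal \cite{GPPR04}. For $\eps>0$, the best bound we know of is the Steiner spanner of Bhore et al.\ \cite{BKK25}, which has $O(\frac{k}{\eps}\log\frac{\alpha(k)}{\eps}\log\frac1\eps)$ edges, where $\alpha$ is the inverse Ackermann function. The factor $1/\eps$ comes from \emph{portals}: one separates $G$ by shortest paths and connects each vertex to $1/\eps$ points on each relevant path \cite{KS98,Kle02,Tho04}. The same factor appears in the distance labels of Thorup \cite{Tho04} and in the tree covers of Bartal, Fandina, and Neiman \cite{BFN22}.

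Finite subsets of the Euclidean plane are planar metrics, and for them the right bound is $\tilde\Theta(k/\sqrt\eps)$ \cite{LS19,BT22}. This saving comes from the Pythagorean theorem: moving the midpoint of a unit segment sideways by $\sqrt\eps$ lengthens it by only $O(\eps)$. Shortest paths in a planar graph obey no such rule. This leaves the following question.
\begin{center}
\emph{Are planar metrics harder to approximate than the Euclidean plane,\\ or do about $k/\sqrt\eps$ edges always suffice?}
\end{center}

\subsection{Our Results}

We show that the Euclidean exponent holds in every planar graph. Below, $\eps^{-o(1)}$ stands for $2^{O(\sqrt{\log(1/\eps)\log\log(1/\eps)})}$, and $0<\eps<1/100$.

\begin{theorem}\label{thm:main}
Every edge-weighted planar graph with $k$ terminals has a $(1+\eps)$-emulator with $k\cdot\eps^{-1/2-o(1)}$ edges. The emulator is a Steiner spanner.
\end{theorem}

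The bound has no further dependence on $k$, on $|V(G)|$, or on the edge lengths. It also applies to $k$ points in a polygonal domain with holes, or on a polyhedral terrain, because the union of shortest paths between the points is a plane graph.

The exponent cannot be improved, even with arbitrary extra vertices. This follows from the grid of Gavoille, Peleg, P\'erennes, and Raz \cite{GPPR04}, and we include the derivation for completeness.

\begin{theorem}\label{thm:lower}
For every $k\ge\eps^{-1/2}$, there is an edge-weighted planar graph with $k$ terminals for which every $(1+\eps)$-emulator has $\Omega\big(k\cdot\eps^{-1/2}/\log(1/\eps)\big)$ edges.
\end{theorem}

Theorem~\ref{thm:main} rests on a replacement for portals. Throughout, $t\ge16$, logarithms are in base $2$, and $h(t)$ denotes a bound of the form
\[
h(t)=\sqrt t\cdot 2^{O(\sqrt{\log t\log\log t})}.
\]
The hidden constant is absolute, but may grow from one statement to the next. In particular, $h(t)$ absorbs powers of $\log t$ and constant-factor changes of $t$.

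\begin{theorem}\label{thm:hubs}
Let $G$ be an edge-weighted planar graph on $n\ge2$ vertices, and let $\Delta>0$. There are sets $\hub(x)\subseteq V(G)$ of size at most $h(t)\log^4 n$, one for each vertex $x$, such that whenever $\dist_G(u,v)\le\Delta$, some $z\in\hub(u)\cap\hub(v)$ satisfies
\[
\dist_G(u,z)+\dist_G(z,v)\le\dist_G(u,v)+\Delta/t.
\]
\end{theorem}

A \emph{$(1+\eps)$-tree cover} is a family of edge-weighted trees containing $T$, such that no tree shortens a terminal distance, and each terminal distance is preserved within $1+\eps$ by some tree. A \emph{$(1+\eps)$-distance labeling} gives each terminal a label, such that the distance between two terminals can be estimated within $1+\eps$ from their two labels alone.

\begin{theorem}\label{thm:trees}
Every edge-weighted planar graph with $k\ge2$ terminals has a $(1+\eps)$-tree cover with $\eps^{-1/2-o(1)}\log^5k$ trees. It also has a $(1+\eps)$-distance labeling in which each label consists of $\eps^{-1/2-o(1)}\log^6k$ indices and distances.
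\end{theorem}

The exponent $1/2$ is again optimal in both statements (Appendix~\ref{apd:lower}). The previous bounds were $O(\eps^{-1}\log^2k)$ trees \cite{BFN22}, $O(\eps^{-3}\log(1/\eps))$ trees \cite{CCL23}, and labels of $O(\eps^{-1}\log k)$ words \cite{Tho04}. Theorem~\ref{thm:trees} improves on them once $1/\eps$ exceeds a fixed power of $\log k$. We do not know how to remove its logarithmic factors, or the factor $\eps^{-o(1)}$ in our upper bounds. Our emulators are not planar, so they do not improve the bounds for planar emulators.

The proof has two parts. The first makes no reference to a graph. It considers functions on a path, any two of which change order at most twice, and covers all pairs of functions by structures that we call \emph{tubes}. The second part turns each tube into a planar digraph in which the relevant shortest paths have length almost zero. A crude constant-factor approximation in that digraph then gives an almost exact route in $G$.

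\paragraph{Related Work.}
For unweighted graphs, Abboud, Gawrychowski, Mozes, and Weimann \cite{AGMW18} gave labels of size $\tilde O(\sqrt t)$ for $t\times t$ unit-Monge matrices, and Rotbart and Weimann \cite{RW26} gave near-optimal exact labels for the vertices of one face. These are the closest earlier square-root savings in planar graphs, and Section~\ref{sec:overview} starts from the same phenomenon. Chang, Gawrychowski, Mozes, and Weimann \cite{CGMW18} built exact emulators of size $\tilde O(\min\{k^2,\sqrt{kn}\})$ for unweighted planar graphs. Restrictions on the distance functions along a face were used in \cite{LP19,FMW26}, and our Claim~\ref{clm:turn} is a standard fact of this kind. Like \cite{LTZ25}, we describe a planar metric by the few places where the relative position of its shortest paths changes.

Our potential function and reweighting argument are modeled on partition theorems in range searching \cite{CW89,Mat92}. The separator tools are Thorup's \cite{Tho04}. The reduction to additive error through nets, and the use of separators to form small subproblems, follow the outline of \cite{BKK25}.

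\paragraph{Organization.}
Section~\ref{sec:overview} explains the approach on a special case. Section~\ref{sec:tubes} constructs the tubes, and Section~\ref{sec:hubs} converts them into hubs and proves Theorem~\ref{thm:hubs}. Section~\ref{sec:emulator} proves Theorems~\ref{thm:main} and~\ref{thm:trees}. The appendices contain the proofs of the separator tools and of Theorem~\ref{thm:lower}.

\section{Technical Overview: the Ordered Case}\label{sec:overview}

This section is informal, and the proofs do not depend on it.

Let $P=(s_0,\ldots,s_m)$ be a shortest path of length $t$, with a set $U$ of vertices on one side and a set $V$ on the other. Let $a_u(i)$ be the distance from $u\in U$ to $s_i$, and let $b_v(i)$ be the distance from $v\in V$ to $s_i$. We want to approximate
\[
D(u,v)=\min_i\big(a_u(i)+b_v(i)\big)
\]
with additive error $O(1)$. Portals at unit spacing do this with $t$ hubs per vertex. No common set of $o(t)$ hubs works, because two nearby vertices of $P$ need a hub close to them. The hubs must therefore depend on the vertex.

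\subsection*{Ordered functions}

Suppose that $U$ can be ordered so that $a_{u'}-a_u$ is nondecreasing whenever $u$ precedes $u'$, and likewise for $V$. This is the typical situation when all terminals lie on one face. Then $D$ is a Monge matrix: the alternating sums of its $2\times2$ contiguous submatrices all have the same sign. Think of their absolute values as masses. They telescope to a total of $O(t)$.

Cut the rows into $O(\sqrt t)$ strips of mass at most $\sqrt t$. Then cut each strip, between columns, into $O(\sqrt t)$ rectangles of mass below $1$. Each row and each column meets $O(\sqrt t)$ rectangles. On one rectangle, $D(u,v)$ is within $1$ of a sum $f(u)+g(v)$, just as if all its shortest paths went through one hub.

\subsection*{Turns}

In general there is no such order, because $a_{u'}-a_u$ can rise and then fall. Planarity only guarantees that it changes direction at most twice. We call these changes \emph{turns}. Cutting $P$ into pieces divides the turns among the pieces, so most pairs become ordered on each piece. However, every pair $(u,v)$ must then be handled in every piece, and doing this naively loses a polynomial factor.

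To see what bound to expect, draw the slopes of $-a_u$ and of $b_v$ as curves. Two curves from the same side cross at their turns, and the curves of $u$ and $v$ cross at the optimum of $a_u+b_v$. An arrangement with $X$ crossings can typically be divided into $t$ cells that the curves enter about $\sqrt{tX}$ times in total. This is $\sqrt t$ per curve when $X$ is quadratic. We cannot quote such a partition theorem, since $a_u+b_v$ may have many local optima, and each is another crossing. Instead we prove the bound $\sqrt{tX}$ by a recursion in which each pair $(u,v)$ counts only once.

One step of the recursion sorts the larger side, say $V$, into groups, and sets aside the vertices involved in many turns. For a fixed $u$, the optimum moves monotonically along $P$ as $v$ passes through the groups. So $u$ needs almost disjoint parts of $P$ for different groups, and its turns are not duplicated. The vertices set aside are handled by cutting $P$, and their turns pay for this.

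\subsection*{Summary and generalization to all of $G$}

The recursion ends with tubes. A tube carries a potential function along which the shortest paths assigned to it are almost tight. After subtracting the potential from the edge lengths, these paths have length at most $1$ in a planar digraph, where polylogarithmically many hubs suffice for a constant-factor approximation. Separators extend the result from one path $P$ to all of $G$.

This costs a factor of $\mathsf{polylog}(n)$. For the emulator, we remove that factor by applying Theorem~\ref{thm:hubs} only to sets of $O(t)$ vertices.

\section{The General Case: Constructing the Tubes}\label{sec:tubes}

\subsection{Instances and tubes}

A \emph{window} is a nonempty finite interval of integers, which we call \emph{positions}. A \emph{link} of a window $W$ is a pair $e=(i-1,i)$ of positions in $W$. For $g:W\to\mathbb R$, let $\partial g(e)=g(i)-g(i-1)$. We write $g\preceq g'$ if $\partial g(e)\le\partial g'(e)$ on every link, and call $g,g'$ \emph{comparable} if $g\preceq g'$ or $g'\preceq g$.

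List the numbers $\partial g(e)-\partial g'(e)$ from left to right and delete the zeros. Let $\turn(g,g')$ be the number of sign changes in this list. Then $\turn(g,g')=0$ iff $g,g'$ are comparable. For $r\ge1$, we have $\turn(g,g')\ge r$ iff there are $r+2$ positions along which $g-g'$ strictly rises and falls in alternation.

The \emph{width} of a family $(b_v)_{v\in V}$ of functions on a window $J$ is
\[
\wid(V,J)=\sum_{\text{links }e\text{ of }J}\Big(\max_{v\in V}\partial b_v(e)-\min_{v\in V}\partial b_v(e)\Big).
\]

\begin{observation}\label{obs:basic}
The following hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If some subwindows of $W$ pairwise share no link, then the turns of $g,g'$ on them sum to at most their turns on $W$. The same holds for widths.
\item If $g\preceq g'$, then for every $a$, the leftmost minimizer of $a+g'$ is at most that of $a+g$.
\item For $\sigma>0$, the positions of $J$ can be partitioned into at most $1+\wid(V,J)/\sigma$ windows, on each of which $V$ has width less than $\sigma$.
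\end{enumerate}
\end{observation}
\begin{proof}
Item (i) is immediate. For (ii), if $i$ minimizes $a+g$ and $j>i$, then $(a+g')(j)-(a+g')(i)\ge(a+g)(j)-(a+g)(i)\ge0$. For (iii), scan $J$ from the left and make each window as long as possible. Every window but the last, together with the link that follows it, has width at least $\sigma$.
\end{proof}

An \emph{instance} $I$ consists of a window $W$ and two finite nonempty families $(a_u)_{u\in U}$ and $(b_v)_{v\in V}$ of real functions on $W$, such that any two functions in the same family have at most two turns. Functions may be repeated. The elements of the disjoint sets $U$ and $V$ are called \emph{points}. We define
\[
w(I)=\min\{\wid(U,W),\wid(V,W)\},\qquad D(u,v)=\min_{i\in W}\big(a_u(i)+b_v(i)\big),
\]
and let $\opt(u,v)$ be the leftmost position attaining $D(u,v)$. We call $w(I)$ the width of $I$.

A \emph{tube} is a tuple $(U',V',J,\phi)$, where $U'\subseteq U$, $V'\subseteq V$, $J\subseteq W$ is a window, and $\phi:J\to\mathbb R$. It \emph{serves} the pair $(u,v)\in U'\times V'$ if $\opt(u,v)\in J$ and
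\begin{equation}\label{eq:serve}
\min_{i\in J}\big(a_u(i)+\phi(i)\big)+\min_{i\in J}\big(b_v(i)-\phi(i)\big)\ge D(u,v)-1.
\end{equation}
A \emph{cover} is a family of tubes that together serve all pairs in $U\times V$. Its cost is the sum of $|U'|+|V'|$ over its tubes, and $\cost(I)$ is the minimum cost of a cover. These definitions are symmetric in $U$ and $V$, after negating $\phi$. The goal of this section is the following lemma.

\begin{lemma}\label{lem:tubes}
Every instance $I$ with $w(I)\le t$ has $\cost(I)\le h(t)\cdot(|U|+|V|)$.
\end{lemma}

\subsection{Simplifying the instance}

Only one family of an instance needs to have small width. We first show that the other can be given small width too, without creating turns.

\begin{lemma}\label{lem:flatten}
Suppose $\wid(U,W)<\sigma$. Then there are functions $(\tilde b_v)_{v\in V}$ on $W$ such that
\begin{enumerate}[label=\textup{(\roman*)}]
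\item the family $(\tilde b_v)$ has width less than $\sigma$;
\item $\turn(\tilde b_v,\tilde b_{v'})\le\turn(b_v,b_{v'})$ for all $v,v'$; and
\item every cover of the instance formed by $(a_u)$ and $(\tilde b_v)$ is a cover of the original instance.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose functions $g^-,g^+$ with $\partial g^-(e)<\partial a_u(e)<\partial g^+(e)$ for all $u$ and $e$, and with $\sum_e(\partial g^+(e)-\partial g^-(e))<\sigma$. Define
\[
K(i,j)=\begin{cases}g^+(i)-g^+(j)&\text{if }i\ge j,\\ g^-(i)-g^-(j)&\text{if }i\le j,\end{cases}
\qquad\quad
\tilde b_v(j)=\min_{i\in W}\big(b_v(i)+K(i,j)\big).
\]
For a link $e=(j-1,j)$, the difference $K(i,j)-K(i,j-1)$ equals $-\partial g^-(e)$ if $i<j$, and $-\partial g^+(e)$ if $i\ge j$. Hence $\partial\tilde b_v(e)$ lies between these two values, which proves (i). This difference is also nonincreasing in $i$, so
\begin{equation}\label{eq:monge}
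K(i',j)+K(i,j')\le K(i,j)+K(i',j')\qquad\text{whenever }i'\le i\text{ and }j<j'.
\end{equation}

For (ii), let $\delta=b_v-b_{v'}$ and $\tilde\delta=\tilde b_v-\tilde b_{v'}$. Take an increasing sequence of positions along which $\tilde\delta$ strictly alternates, and call its members peaks and valleys accordingly. For a peak $j$, let $\iota(j)$ attain the minimum defining $\tilde b_{v'}(j)$. Then $\delta(\iota(j))\ge\tilde\delta(j)$. For a valley $j$, let $\iota(j)$ attain the minimum defining $\tilde b_v(j)$. Then $\delta(\iota(j))\le\tilde\delta(j)$. So it suffices to show that $\iota$ is increasing.

Let $j<j'$ be consecutive in the sequence. By exchanging $v$ and $v'$ if necessary, assume that $j$ is a peak. Put $i=\iota(j)$ and $i'=\iota(j')$. If $i'\le i$, then \eqref{eq:monge} gives
\[
\tilde b_v(j)+\tilde b_{v'}(j')\le b_v(i')+K(i',j)+b_{v'}(i)+K(i,j')\le\tilde b_v(j')+\tilde b_{v'}(j).
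\]
This says $\tilde\delta(j)\le\tilde\delta(j')$, a contradiction.

For (iii), note that $K(j,j)=0$, and that $K(i,j)>a_u(i)-a_u(j)$ for $i\ne j$. In the expression
\[
a_u(j)+\tilde b_v(j)=\min_i\big(a_u(j)+K(i,j)+b_v(i)\big),
\]
the term $i=j$ equals $a_u(j)+b_v(j)$, and every other term is strictly larger than $D(u,v)$. So $D(u,v)$ and $\opt(u,v)$ are the same in both instances. Since $\tilde b_v\le b_v$, inequality \eqref{eq:serve} for $\tilde b_v$ implies it for $b_v$.
\end{proof}

\subsection{Description of a recursive step}\label{sec:step}

Fix an integer $\rho\ge2$. For an instance $I$, write $p=|U|$ and $q=|V|$. Let $F_U$ be the total number of turns over all unordered pairs in $U$, and define $F_V$ likewise. Then $F_U\le p^2$ and $F_V\le q^2$. Our potential is
\[
\Phi(I)=\sqrt{w(I)\cdot X(I)}+p+q,\qquad\text{where}\quad X(I)=pq+\rho^2(F_U+F_V)\le\rho^2(p+q)^2.
\]

\begin{lemma}\label{lem:step}
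There is an absolute constant $C\ge1$ with the following property. If $w=w(I)\ge\rho^6$ and $\max\{p,q\}\ge\rho$, then there is a finite collection of instances $I_\alpha$, each of width less than $w/\rho$, such that
\[
\cost(I)\le\sum_\alpha\cost(I_\alpha)\qquad\text{and}\qquad\sum_\alpha\Phi(I_\alpha)\le C\log w\cdot\Phi(I).
\]
\end{lemma}

We construct the instances here and analyze them in Section~\ref{sec:analysis}. By symmetry, assume $q\ge p$. By Lemma~\ref{lem:flatten}, we may also assume $\wid(V,W)<2w$. Applying that lemma does not increase the number of turns, so the values $F_U$, $F_V$ and $X=X(I)$ of the original instance remain valid upper bounds. Set
\[
M=\sqrt{wX},\qquad s=\lceil q/\rho\rceil\le 2q/\rho,\qquad\tau=\frac{wq}{\rho M}.
\]
From $pq\le X\le4\rho^2q^2$ and $w\ge\rho^6$, we get
\begin{equation}\label{eq:params}
M^2\ge wpq,\qquad M\ge\rho^3p,\qquad\tau\ge\frac{\sqrt w}{2\rho^2}\ge1.
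\end{equation}

\paragraph{Step 1. Forming the groups.}
Call $v\in V$ \emph{irregular} if $b_v$ is incomparable with the functions of more than $s$ other points of $V$, and \emph{regular} otherwise. Let $V_0$ be the set of irregular points. Every incomparable pair has a turn, so
\begin{equation}\label{eq:irregular}
|V_0|\le 2F_V/s\le2\rho F_V/q.
\end{equation}

Order $V$ as $v_1,\ldots,v_q$ by nondecreasing total rise $b_v(\max W)-b_v(\min W)$. If $j\le r$ and $b_{v_j},b_{v_r}$ are comparable, then $b_{v_j}\preceq b_{v_r}$.

For $1\le r\le q$, let $c_r$ be a function such that, on every link $e$, the value $\partial c_r(e)$ is the $r$-th smallest of the $q$ values $\partial b_v(e)$. Put $c_r=c_1$ for $r<1$ and $c_r=c_q$ for $r>q$. Then $c_r\preceq c_{r+1}$ for all $r$.

\begin{observation}\label{obs:sandwich}
If $v_r$ is regular, then $c_{r-s}\preceq b_{v_r}\preceq c_{r+s}$.
\end{observation}
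\begin{proof}
At least $r-s$ of the points $v_1,\ldots,v_r$ have functions that are $\preceq b_{v_r}$. So on each link, at least $r-s$ of the $q$ values are at most $\partial b_{v_r}(e)$. This gives the first relation, and the second is symmetric.
\end{proof}

For $1\le y\le\lceil q/s\rceil$, the \emph{group} $V_y$ consists of the regular points $v_r$ with $(y-1)s<r\le ys$. We ignore empty groups. There are at most $\rho$ groups, each of size at most $s$. By Observation~\ref{obs:sandwich},
\[
c_{(y-2)s}\preceq b_v\preceq c_{(y+1)s}\qquad\text{for all }v\in V_y.
\]
Telescoping within each residue class of $y$ modulo $3$ gives
\begin{equation}\label{eq:widths}
\sum_{y\ge1}\wid(V_y,W)\le3\,\wid(V,W)<6w.
\end{equation}

\paragraph{Step 2. Locating the optima.}
For $u\in U$ and any integer $y$, let $\pi_y(u)$ be the leftmost minimizer of $a_u+c_{ys}$. Define the window
\[
J_y(u)=[\pi_{y+1}(u),\,\pi_{y-2}(u)].
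\]
By Observation~\ref{obs:basic}(ii), $\pi_y(u)$ is nonincreasing in $y$, and the following two properties hold.
\begin{enumerate}[label=(J\arabic*)]
\item If $y\ge1$ and $v\in V_y$, then $\opt(u,v)\in J_y(u)$.\label{J1}
\item If $y\ne y'$ and $y\equiv y'\pmod3$, then $J_y(u)$ and $J_{y'}(u)$ share no link.\label{J2}
\end{enumerate}

\paragraph{Step 3. Cutting the window.}
For each group $V_y$ separately, use Observation~\ref{obs:basic}(iii) to partition $W$ into \emph{segments} on which $V_y$ has width less than $w/\rho$. Use it again to partition each segment into \emph{atoms} on which $V_y$ has width less than $\tau$. By \eqref{eq:widths}, over all groups there are at most $7\rho$ segments and at most $7\rho+6w/\tau$ atoms.

Over the atoms of each segment, in their left-to-right order, build a balanced binary tree. The union of the atoms below a node is a window, which we call a \emph{block} of the group. Since $\tau\ge1$, a segment has at most $1+w$ atoms, so every tree has at most $L=O(\log w)$ levels.

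\paragraph{Step 4. Creating the sub-instances.}
We write $(U',V',Z)$ for the instance obtained by restricting the functions of $U'$ and $V'$ to the window $Z$. We create instances of three types, omitting any with an empty side.
\begin{itemize}
\item \textbf{Type 1.} For each group $V_y$ and each of its blocks $Z$, create $(U',V_y,Z)$. Here $U'$ is the set of $u$ for which $Z$ is a maximal block of this group contained in $J_y(u)$.
\item \textbf{Type 2.} For each group $V_y$ and each of its atoms $Z$, create $(U',V_y,Z)$. Here $U'$ is the set of $u$ for which $Z$ meets $J_y(u)$ but is not contained in it.
\item \textbf{Type 3.} Partition $W$ into at most $1+2\rho\le3\rho$ windows $Z$ on which $V_0$ has width less than $w/\rho$. For each of them, create $(U,V_0,Z)$.
\end{itemize}
All of these instances have width less than $w/\rho$.

\subsection{Analysis of the recursion}\label{sec:analysis}

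\begin{claim}\label{clm:cover}
$\cost(I)\le\sum_\alpha\cost(I_\alpha)$.
\end{claim}
\begin{proof}
Fix a pair $(u,v)$. We show that some sub-instance contains $u$, $v$ and the position $\opt(u,v)$. If $v\in V_0$, a Type 3 instance does. Otherwise $v\in V_y$ for some $y\ge1$, and by \ref{J1} the atom of $V_y$ containing $\opt(u,v)$ meets $J_y(u)$. If this atom lies inside $J_y(u)$, then it lies in a maximal block inside $J_y(u)$, which gives a Type 1 instance. If not, it gives a Type 2 instance.

In that sub-instance, $D(u,v)$ and $\opt(u,v)$ are unchanged. A tube that serves the pair there therefore serves it in $I$.
\end{proof}

Let $p_\alpha,q_\alpha,w_\alpha,F_{U,\alpha},F_{V,\alpha},X_\alpha$ be the parameters of $I_\alpha$. The turns of $U$ in Type 2 instances need a separate argument. So let $X'_\alpha=X_\alpha-\rho^2F_{U,\alpha}$ for Type 2, and let $X'_\alpha=X_\alpha$ for the other types.

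\begin{claim}\label{clm:sums}
We have
\[
\sum_\alpha p_\alpha=O(LM),\qquad\sum_\alpha q_\alpha=O(M+q),\qquad\sum_\alpha w_\alpha=O(Lw),\qquad\sum_\alpha X'_\alpha=O(LX).
\]
\end{claim}
\begin{proof}
A point $u$ lies in at most $2L$ Type 1 instances per segment, at most two Type 2 instances per group, and at most $3\rho$ Type 3 instances. Hence $\sum p_\alpha=O(\rho Lp)$, which is $O(LM)$ by \eqref{eq:params}.

There are $O(\rho+w/\tau)$ instances of Types 1 and 2, each with $q_\alpha\le s$. Their total is $O(q+qw/(\rho\tau))=O(q+M)$. By \eqref{eq:irregular}, the total for Type 3 is at most
\[
3\rho|V_0|\le3\rho\sqrt{|V_0|\,q}\le3\rho\sqrt{2\rho F_V}\le3\sqrt{2\rho X}\le3M.
\]

Each link lies in at most $L$ blocks of a given group. So Observation~\ref{obs:basic}(i) and \eqref{eq:widths} give $\sum w_\alpha=O(Lw)$. For the same reason, and because the sets $V_0,V_1,\ldots$ are disjoint, $\sum F_{V,\alpha}=O(LF_V)$.

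For Types 1 and 2, we have $\sum p_\alpha q_\alpha\le s\cdot O(\rho Lp)=O(Lpq)$. For Type 3, \eqref{eq:irregular} and $p\le q$ give
\[
\sum p_\alpha q_\alpha\le3\rho p|V_0|\le6\rho^2F_V\le6X.
\]

It remains to bound $\sum F_{U,\alpha}$ over Types 1 and 3. Type 3 contributes at most $F_U$. For Type 1, fix $u,u'\in U$. For each group $V_y$, the Type 1 instances that contain $u$ have disjoint windows, all inside $J_y(u)$. By \ref{J2}, these windows, taken over all groups, split into three classes in each of which no two share a link. So $u,u'$ contribute at most $3\,\turn(a_u,a_{u'})$, and Type 1 contributes at most $3F_U$ in total.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:step}]
A Type 2 instance has $w_\alpha<\tau$ and $F_{U,\alpha}\le p_\alpha^2$, and the values $p_\alpha$ of these instances sum to at most $2\rho p$. Therefore
\[
\sum_{\text{Type 2}}\sqrt{w_\alpha\rho^2F_{U,\alpha}}\le2\rho^2p\sqrt\tau\le2M,
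\]
where the last step uses $\rho^4p^2\tau=\rho^3p\cdot wpq/M\le M^2$, by \eqref{eq:params}. The Cauchy--Schwarz inequality and Claim~\ref{clm:sums} now give
\[
\sum_\alpha\sqrt{w_\alpha X_\alpha}\le\sqrt{\sum_\alpha w_\alpha\cdot\sum_\alpha X'_\alpha}+2M=O(LM).
\]
Thus $\sum\Phi(I_\alpha)=O(L(M+q))=O(\log w)\cdot\Phi(I)$. Claim~\ref{clm:cover} completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:tubes}]
We first treat the instances to which Lemma~\ref{lem:step} does not apply. If $\max\{p,q\}<\rho$, serve each pair by its own tube, with $J=\{\opt(u,v)\}$ and $\phi=0$. This costs $2pq\le\rho(p+q)$.

If $w(I)<\rho^6$, assume by symmetry that $\wid(V,W)=w(I)$. Partition $W$ into at most $1+\rho^6$ windows $J$ on which $V$ has width less than $1$. Fix any $v_0\in V$, and take the tubes $(U,V,J,\phi)$ with $\phi$ the restriction of $b_{v_0}$. Each function $b_v-\phi$ varies by less than $1$ on $J$. So if $i$ minimizes $a_u+\phi$ on $J$, the left side of \eqref{eq:serve} is at least $a_u(i)+b_v(i)-1\ge D(u,v)-1$. These tubes therefore form a cover.

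In both cases $\cost(I)\le2\rho^6\,\Phi(I)$. By induction on $d$ and Lemma~\ref{lem:step}, every instance with $w(I)\le t$ and $w(I)<\rho^{d+6}$ satisfies
\[
\cost(I)\le2\rho^6(C\log t)^d\,\Phi(I).
\]
Take $d=\lfloor\log t/\log\rho\rfloor$, and note that $\Phi(I)\le2\rho\sqrt t\,(p+q)$. Choosing $\rho=\lceil2^{\sqrt{\log t\log\log t}}\rceil$ proves the lemma.
\end{proof}

Lemma~\ref{lem:tubes} bounds the average number of tubes containing a point. Reweighting turns this into a bound for every point.

\begin{corollary}\label{cor:worst}
Every instance with $N$ points and width at most $t$ has a cover in which each point lies in at most $h(t)\log N$ tubes.
\end{corollary}
\begin{proof}
Let $\Lambda$ be the factor $h(t)$ from Lemma~\ref{lem:tubes}. Give each point $x$ a weight $m_x=1$, and perform $R=4\lceil\log N\rceil$ rounds.

In each round, replace every point $x$ by $m_x$ copies, apply Lemma~\ref{lem:tubes}, and keep for each $x$ the copy lying in the fewest tubes. This gives a cover of the original instance with $\sum_x m_x\deg(x)\le\Lambda\sum_xm_x$, where $\deg(x)$ counts the tubes containing $x$. Call $x$ \emph{heavy} if $\deg(x)>8\Lambda$. Remove the heavy points from this round's tubes, and double their weights.

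The total weight grows by a factor of at most $9/8$ per round. So each point is heavy in at most $\log N+R\log(9/8)<R/2$ rounds. Every pair thus has a round in which neither point is heavy, and it is served in that round. The tubes of all rounds form the required cover.
\end{proof}

\section{The General Case: From Tubes to Hubs}\label{sec:hubs}

\subsection{Separator tools}

The three statements in this subsection are forms of Thorup's decomposition of planar digraphs \cite{Tho04}. Appendix~\ref{apd:tools} derives them from the planar separator theorem. In all three, $\Gamma$ is a planar digraph on $n\ge2$ vertices with nonnegative arc lengths, and $\Delta>0$. They apply to undirected graphs by replacing each edge with two arcs. A \emph{root path} of a rooted tree is the path from a vertex to the root.

\begin{lemma}\label{lem:slabs}
There is a collection of connected planar graphs, called \emph{slabs}, each with a rooted spanning tree, such that the following hold.
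\begin{enumerate}[label=\textup{(\roman*)}]
\item The non-root vertices of each slab are vertices of $\Gamma$, and each vertex of $\Gamma$ is in at most three slabs.
\item Every directed path of length at most $\Delta$ is, ignoring directions, a path in some slab that avoids the root.
\item The non-root vertices of any root path are covered by three shortest directed paths of $\Gamma$, each of length at most $\Delta$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:paths}
Each vertex $x$ can be assigned a set $\qset(x)$ of $O(\log n)$ shortest directed paths, each of length at most $\Delta$, such that every directed $u$-$v$ path of length at most $\Delta$ meets some path in $\qset(u)\cap\qset(v)$.
\end{lemma}

\begin{corollary}\label{cor:crude}
Each vertex $x$ can be assigned a set $S(x)$ of $O(\log^2n)$ vertices, such that whenever $\dist_\Gamma(u,v)\le1$, some $z\in S(u)\cap S(v)$ satisfies $\dist_\Gamma(u,z)+\dist_\Gamma(z,v)\le3$.
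\end{corollary}

\subsection{Hubs for one shortest path}

\begin{lemma}\label{lem:onepath}
Let $G$ be an edge-weighted planar graph on $n\ge2$ vertices, and let $P=(s_0,\ldots,s_m)$ be a shortest path in $G$ of length at most $t$. There are sets $\hub_P(x)\subseteq V(G)$ of size at most $h(t)\log^3n$, such that for all vertices $u,v$, some $z\in\hub_P(u)\cap\hub_P(v)$ satisfies
\[
\dist_G(u,z)+\dist_G(z,v)\le\min_i\big(\dist_G(u,s_i)+\dist_G(s_i,v)\big)+3.
\]
\end{lemma}

We prove the lemma in three steps.

\subsubsection*{Step 1. Cutting along the path}

Delete every edge outside $P$ that has both ends on $P$. This changes no distance. Fix a plane drawing, and extend the curve of $P$ slightly beyond both ends, so that every other edge incident to $P$ is attached on its left or on its right. Let $G_1$ be the component containing $P$ after deleting the edges attached on the right. Define $G_2$ likewise by deleting those on the left.

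A shortest path from a vertex $x$ to $s_i$ may be assumed to follow $P$ from the moment it first reaches $P$. Hence
\begin{equation}\label{eq:sides}
\dist_G(x,s_i)=\min\{\dist_{G_1}(x,s_i),\,\dist_{G_2}(x,s_i)\},
\end{equation}
where a distance is infinite if $x$ is not in the graph. In each $G_\sigma$, the vertices $s_0,\ldots,s_m$ lie in this order on one face.

\begin{claim}\label{clm:turn}
For $u,u'\in V(G_\sigma)$, the functions $i\mapsto\dist_{G_\sigma}(u,s_i)$ and $i\mapsto\dist_{G_\sigma}(u',s_i)$ have at most two turns.
\end{claim}
\begin{proof}
Let $\delta(x)=\dist_{G_\sigma}(u,x)-\dist_{G_\sigma}(u',x)$. Suppose there are three turns. Then $\delta$ strictly alternates along five vertices of $P$. After possibly exchanging $u$ and $u'$, the pattern is low, high, low, high, low.

Take both high vertices and the two low vertices that are next to the smaller high value in this pattern. These four vertices appear on $P$ with their $\delta$-values alternately below and above some threshold $\theta$.

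If $y$ lies on a shortest $u$-$x$ path, then $\delta(y)\le\delta(x)$ by the triangle inequality. So the set $\{x:\delta(x)<\theta\}$ induces a connected subgraph. By symmetry, so does $\{x:\delta(x)>\theta\}$. We obtain two disjoint paths joining interleaved pairs of vertices on one face, which is impossible in a plane graph.
\end{proof}

For each of the four choices $\sigma,\sigma'\in\{1,2\}$, form the instance with $W=\{0,\ldots,m\}$, with $U$ and $V$ disjoint copies of $V(G_\sigma)$ and $V(G_{\sigma'})$, and with
\[
a_u(i)=\dist_{G_\sigma}(u,s_i),\qquad b_v(i)=\dist_{G_{\sigma'}}(v,s_i).
\]
Across a link, each function changes by at most the length of the corresponding edge of $P$. So the width is at most $2t$. By Corollary~\ref{cor:worst}, each of the four instances has a cover in which every point lies in at most $h(t)\log n$ tubes.

\subsubsection*{Step 2. Turning a tube into a digraph}

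Fix a tube $(U',V',J,\phi)$ of the instance for $\sigma,\sigma'$. Take disjoint copies of $G_\sigma$ and $G_{\sigma'}$, and replace each edge by two opposite arcs of the same length. For each $i\in J$, add an arc of length $0$ from $s_i$ in the first copy to $s_i$ in the second. The resulting digraph $\Gamma$ is planar, since the vertices $s_i$ lie in order on one face of each copy.

Define a potential on $V(\Gamma)$ by
\[
\psi(x)=\begin{cases}\phantom{-}\min_{i\in J}\big(a_x(i)+\phi(i)\big)&\text{in the first copy},\\[2pt] -\min_{i\in J}\big(b_x(i)-\phi(i)\big)&\text{in the second copy}.\end{cases}
\]
Give an arc $(x,y)$ of length $\ell$ the \emph{reduced length} $\ell-\psi(x)+\psi(y)$.

All reduced lengths are nonnegative. Within a copy, this follows from the triangle inequality. For the arc added at $i\in J$, it holds because $\psi(s_i)\le\phi(i)$ in the first copy and $\psi(s_i)\ge\phi(i)$ in the second.

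Apply Corollary~\ref{cor:crude} to $\Gamma$ with the reduced lengths. For each point $x\in U'\cup V'$, add the vertices of $S(x)$, viewed as vertices of $G$, to $\hub_P(x)$. After doing this for all tubes of all four instances, each set $\hub_P(x)$ has size at most $h(t)\log^3n$.

\subsubsection*{Step 3. Bounding the error}

Fix vertices $u,v$. By \eqref{eq:sides}, in one of the four instances $D(u,v)$ equals the minimum in the statement of Lemma~\ref{lem:onepath}. Take a tube serving $(u,v)$ in that instance, and its digraph $\Gamma$.

Since $\opt(u,v)\in J$, the digraph contains a $u$-$v$ path of length $D(u,v)$. Its reduced length is $D(u,v)-\psi(u)+\psi(v)$. This is nonnegative, and it is at most $1$ by \eqref{eq:serve}.

Corollary~\ref{cor:crude} therefore gives a common hub $z$ and a $u$-$v$ walk through $z$ of reduced length at most $3$. The true length of this walk is at most
\[
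3+\psi(u)-\psi(v)\le3+D(u,v).
\]
It projects to a walk of the same length in $G$. This proves Lemma~\ref{lem:onepath}.\qed

\begin{proof}[Proof of Theorem~\ref{thm:hubs}]
Scale the lengths so that $\Delta=3t$. Apply Lemma~\ref{lem:paths} to $G$. Apply Lemma~\ref{lem:onepath}, with $3t$ in place of $t$, to each path that it produces, and set
\[
\hub(x)=\bigcup_{P\in\qset(x)}\hub_P(x).
\]
If $\dist_G(u,v)\le\Delta$, then a shortest $u$-$v$ path meets some $P\in\qset(u)\cap\qset(v)$. The hub for $P$ has error at most $3=\Delta/t$.
\end{proof}

\section{Constructing the Emulator and the Tree Cover}\label{sec:emulator}

In this section, every edge that we create joins two vertices of $G$, or copies of them, and its length is their distance in $G$. So no distance is ever shortened, and we only need upper bounds. We write $\dist$ for $\dist_G$, and take $t$ to be a power of $2$.

We use the following result, which is obtained by taking a union of shortest paths and suppressing vertices of degree two.

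\begin{lemma}[\cite{KNZ14}]\label{lem:knz}
For every set $S\subseteq V(G)$, there is an edge-weighted planar graph $G'$ with $S\subseteq V(G')\subseteq V(G)$ and $|V(G')|=O(|S|^4)$, such that $\dist_{G'}\ge\dist_G$ on $V(G')$, with equality on $S$.
\end{lemma}

\subsection{The emulator}

\subsubsection*{Step 1. Reducing to small clusters}

\begin{lemma}\label{lem:clusters}
Let $S\subseteq V(G)$ and $\Delta>0$. There are a set $Y\subseteq V(G)$ with $|Y|\le|S|/4$, and a family of vertex sets called \emph{clusters}, each of size $O(t)$ and of total size $O(|S|)$, with the following property. For all $u,v\in S$ with $\dist(u,v)\le\Delta$, either
\begin{itemize}
\item $u$ and $v$ share a cluster; or
\item some shortest $u$-$v$ path visits vertices $x,x'$ in this order, and there are $y,y'\in Y$ such that $\dist(x,y),\dist(x',y')\le\Delta/t$, the vertices $u,y$ share a cluster, and the vertices $y',v$ share a cluster.
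\end{itemize}
\end{lemma}
\begin{proof}
Let $r=216(t+1)$. Apply Lemma~\ref{lem:slabs}. Consider one slab, and let $S'$ be the set of its vertices in $S$. If $|S'|\le r$, make $S'$ a cluster.

Otherwise, add edges to make the slab a plane triangulation. The duals of the edges outside its spanning tree form a tree on the faces, with maximum degree $3$. Assign each vertex of $S'$ to an incident face, and let the weight of a face be the number of vertices assigned to it, which is at most $3$.

Root the dual tree at a leaf. While its remaining weight exceeds $r$, cut off a deepest subtree of weight at least $r/3$. Such a subtree has weight at most $2r/3+3\le r$. This makes at most $3|S'|/r$ cuts, and leaves connected \emph{parts} of weight at most $r$.

Each cut edge $e$ defines a fundamental cycle $C_e$, whose vertices lie on two root paths. By Lemma~\ref{lem:slabs}(iii), there is a set $Y_e$ of at most $6(t+1)$ vertices of $G$ such that every non-root vertex of $C_e$ is within distance $\Delta/t$ of $Y_e$. For each of the two parts incident to $e$, create a cluster consisting of $Y_e$ and the vertices assigned to that part.

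Let $Y$ be the union of the sets $Y_e$ over all slabs. There are at most $9|S|/r$ cut edges in total. So $|Y|\le54(t+1)|S|/r=|S|/4$, and the clusters have the stated sizes.

Now let $Q$ be a shortest $u$-$v$ path of length at most $\Delta$. It lies in some slab and avoids the root. If that slab was not cut, or if $u,v$ are assigned to the same part, then they share a cluster.

Otherwise, let $e$ and $e'$ be the first and last cut edges on the dual tree path from the part of $u$ to the part of $v$. The cycle $C_e$ divides the sphere into two closed discs, one for each side of $e$ in the dual tree. One disc contains $u$ and the other contains $v$, so $Q$ meets $C_e$ at a vertex $x$. The disc of $C_e$ on the side of $u$ is contained in the disc of $C_{e'}$ on the side of $u$. Hence the subpath of $Q$ from $x$ to $v$ meets $C_{e'}$ at a vertex $x'$. Choose $y\in Y_e$ near $x$ and $y'\in Y_{e'}$ near $x'$.
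\end{proof}

\subsubsection*{Step 2. Handling one scale}

\begin{lemma}\label{lem:scale}
Let $S\subseteq V(G)$ and $\Delta>0$. There is a graph $H$ with at most $h(t)\cdot|S|$ edges such that $\dist_H(u,v)\le\dist(u,v)+32\Delta/t$ for all $u,v\in S$ with $\dist(u,v)\le\Delta$.
\end{lemma}
\begin{proof}
Let $S_0=S$, $\Delta_0=\Delta$, $t_i=2^it$, and $\Delta_{i+1}=(1+2/t_i)\Delta_i$. Since $t\ge16$, every $\Delta_i$ is at most $2\Delta$. Apply Lemma~\ref{lem:clusters} to $S_i,\Delta_i,t_i$, and let $S_{i+1}$ be the resulting set $Y$. Stop when this set is empty.

For each cluster of round $i$, take the graph $G'$ of Lemma~\ref{lem:knz}, which has $O(t_i^4)$ vertices. Apply Theorem~\ref{thm:hubs} to $G'$ with parameters $2\Delta_i$ and $t_i$, and join every vertex of the cluster to its hubs. This adds at most $h(t_i)$ edges per cluster vertex. Any two vertices of the cluster at distance at most $2\Delta_i$ are now connected with additive error at most $2\Delta_i/t_i$.

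We have $|S_i|\le|S|/4^i$, and $h(2t)\le3h(t)$ for all sufficiently large $t$. So the total number of edges is $O(|S|)\sum_i4^{-i}h(2^it)=O(|S|\cdot h(t))$.

We show by downward induction on $i$ that every pair $u,v\in S_i$ at distance at most $\Delta_i$ has additive error at most $\sum_{j\ge i}8\Delta_j/t_j$. This is clear if $u,v$ share a cluster. Otherwise, Lemma~\ref{lem:clusters} gives $y,y'\in S_{i+1}$ with
\[
\dist(u,y)+\dist(y,y')+\dist(y',v)\le\dist(u,v)+4\Delta_i/t_i.
\]
The first and last terms on the left are at most $2\Delta_i$, so each is realized within a cluster with error at most $2\Delta_i/t_i$. The middle term is at most $\Delta_{i+1}$, so the induction hypothesis applies to it. Finally, $\sum_{j\ge0}8\Delta_j/t_j\le32\Delta/t$.
\end{proof}

\subsubsection*{Step 3. Combining the scales}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $t=2^m$ be the smallest power of $2$ with $t\ge144/\eps$. Scale the lengths so that distinct terminals are at distance more than $1$.

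Put $N_j=T$ for $j\le0$. For $j\ge1$, let $N_j$ be a maximal subset of $N_{j-1}$ whose pairwise distances exceed $2^j$. Join each terminal in $N_{j-1}\setminus N_j$ to a terminal of $N_j$ at distance at most $2^j$. This uses $k-1$ edges in total. Along these edges, every terminal is within distance $2^{j+1}$ of $N_j$.

For $j\ge1$, let $S_j$ be the set of terminals in $N_{j-m}$ that have another terminal of $N_{j-m}$ within distance $2^{j+1}$. Add the graph of Lemma~\ref{lem:scale} for $S_j$ and $\Delta=2^{j+1}$. Let $H$ be the union of all these edges.

To bound the size, consider a terminal in $S_j\cap N_{j+2}$. Its nearby terminal lies in $N_{j-m}\setminus N_{j+2}$. Two terminals of $N_{j+2}$ cannot have the same nearby terminal, as they are more than $2^{j+2}$ apart. Hence $|S_j|\le2(|N_{j-m}|-|N_{j+2}|)$. Summing over $j$ gives $\sum_j|S_j|\le2(m+2)k$. So $H$ has at most $k\cdot h(t)$ edges.

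To bound the stretch, let $u,v\in T$ satisfy $2^{j-1}<\dist(u,v)\le2^j$. There are $u',v'\in N_{j-m}$ within distance $2\cdot2^j/t$ of $u,v$ in $H$. They are distinct, and $\dist(u',v')\le\dist(u,v)+4\cdot2^j/t\le2^{j+1}$. So both belong to $S_j$, and
\[
\dist_H(u,v)\le\dist(u,v)+(4+4+64)\cdot2^j/t\le(1+\eps)\dist(u,v).\qedhere
\]
\end{proof}

\subsection{The tree cover}

\begin{proof}[Proof of Theorem~\ref{thm:trees}]
By Lemma~\ref{lem:knz}, assume that $G$ has $O(k^4)$ vertices. Scale the lengths so that all of them exceed $1$, and choose $t=2^m$ as in the previous proof.

For each $j\ge1$, let $\hub_j$ be given by Theorem~\ref{thm:hubs} with $\Delta=2^{j+1}$. Remove from $\hub_j(x)$ all vertices farther than $2^{j+2}$ from $x$, since they are never used. Let $\Lambda=h(t)\log^4k\ge1$ bound the sizes of all these sets.

For a residue class modulo $m$, we build a random tree. We maintain a rooted forest on copies of vertices of $G$, starting with the isolated terminals. We process the scales $j$ of the class in increasing order, up to the scale of the diameter of $G$. At scale $j$ we do the following.
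\begin{itemize}
\item Mark each vertex of $G$ independently with probability $1/(2\Lambda)$.
\item For each current root $x$, if $\hub_j(x)$ contains exactly one marked vertex $z$, make $x$ a child of a new copy of $z$. All roots that choose $z$ at this scale use the same copy.
\end{itemize}
At the end, join the remaining roots by a path.

Just before scale $j$, every vertex is within distance $2^{j-m+3}=8\cdot2^j/t$ of its root. Let $u,v\in T$ satisfy $2^{j-1}<\dist(u,v)\le2^j$, and let $x,y$ be their roots at that moment. Then
\[
\dist(x,y)\le\dist(u,v)+16\cdot2^j/t\le2^{j+1}.
\]
So $x$ and $y$ have a common hub $z$ with error at most $2\cdot2^j/t$. With probability at least
\[
\frac1{2\Lambda}\Big(1-\frac1{2\Lambda}\Big)^{2\Lambda}\ge\frac1{8\Lambda},
\]
the vertex $z$ is the only marked vertex of $\hub_j(x)\cup\hub_j(y)$. In that case, the distance between $u$ and $v$ in the tree is at most $\dist(u,v)+34\cdot2^j/t\le(1+\eps)\dist(u,v)$.

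Take $O(\Lambda\log k)$ independent trees for each of the $m$ classes. By a union bound, with positive probability every pair of terminals is preserved by some tree. The number of trees is at most $h(t)\log^5k$.

For the labels, prune each tree to $O(k)$ vertices by removing non-terminal leaves and suppressing non-terminal vertices of degree two. Each terminal stores its distances to its $O(\log k)$ ancestors in a centroid decomposition of each tree. Two labels then determine the distance in every tree, and the minimum of these is the estimate.
\end{proof}

\appendix

\section{Missing Proofs in Section~\ref{sec:hubs}}\label{apd:tools}

\subsection{Proof of Lemma~\ref{lem:slabs}}

Delete all arcs longer than $\Delta$, and treat each weakly connected component separately. Let $R_{-1}=\emptyset$ and $R_0=\{x_0\}$, for an arbitrary vertex $x_0$. For odd $j$, let $R_j$ be the set of vertices reachable from $R_{j-1}$ within distance $\Delta$. For even $j\ge2$, let $R_j$ be the set of vertices that can reach $R_{j-1}$ within distance $\Delta$. These sets are nested and exhaust the component. Call $R_j\setminus R_{j-1}$ the $j$-th layer.

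For each $j\ge1$, attach the $j$-th layer to $R_{j-1}$ by a shortest-path forest, directed away from $R_{j-1}$ for odd $j$ and towards it for even $j$. Together these forests form a spanning tree, whose restriction to each $R_j$ is connected.

The $j$-th slab is the underlying simple graph on $R_{j+2}$, with $R_{j-1}$ contracted into the root. For $j=0$, the root is instead a new pendant vertex attached to $x_0$. The slab inherits the spanning tree. It consists of the root and three layers, and a root path crosses each layer along a shortest directed path of length at most $\Delta$. This gives (i) and (iii).

For (ii), take a directed path of length at most $\Delta$. Let $j$ be the smallest layer that it meets, say at $x$. Every vertex of the path can reach $x$, or be reached from $x$, within distance $\Delta$. So the path lies in $R_{j+2}\setminus R_{j-1}$.\qed

\subsection{Proof of Lemma~\ref{lem:paths}}

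We use the following form of the planar separator theorem \cite{LT79,Tho04}. Given a planar graph with a rooted spanning tree and a vertex set $Z$, there are three root paths whose removal leaves at most $|Z|/2$ vertices of $Z$ in each component.

In each slab, start with the vertex set $Z$ of each component of the slab minus its root. Choose three root paths of the slab for $Z$. For every $x\in Z$, add to $\qset(x)$ the at most nine shortest directed paths that cover them. Then recurse on the components of $Z$ minus the three root paths. The recursion has depth $O(\log n)$.

A directed path of length at most $\Delta$ lies in some slab and avoids the root. Take a smallest set $Z$ of the recursion that contains it. The path must meet a root path chosen for $Z$, and both of its ends belong to $Z$.\qed

\subsection{Proof of Corollary~\ref{cor:crude}}

Apply Lemma~\ref{lem:paths} with $\Delta=1$. For each resulting path $Q$, fix a balanced binary search tree on its vertices, in path order.

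For $Q\in\qset(x)$, let $\mathsf{first}(x)$ be the first vertex of $Q$ that $x$ reaches within distance $1$. Let $\mathsf{last}(x)$ be the last vertex of $Q$ that reaches $x$ within distance $1$. Put these two vertices, when they exist, and their ancestors in the search tree into $S(x)$.

Suppose a $u$-$v$ path of length at most $1$ meets $Q\in\qset(u)\cap\qset(v)$. Then $\mathsf{first}(u)$ is no later than $\mathsf{last}(v)$ on $Q$, and their lowest common ancestor $z$ lies between them. The walk from $u$ to $\mathsf{first}(u)$, along $Q$ to $\mathsf{last}(v)$, and on to $v$ passes through $z$ and has length at most $3$.\qed

\section{Proof of Theorem~\ref{thm:lower}}\label{apd:lower}

We use a version of the weighted grid of \cite{GPPR04}. Let $\kappa=\lfloor1/(5\sqrt\eps)\rfloor\ge2$ and $B=3\kappa$. For a matrix $z\in\{0,1\}^{\kappa\times\kappa}$, the planar graph $G_z$ has vertices $(i,j)$ for $0\le i,j\le\kappa$, and the following edges:
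\begin{itemize}
\item horizontal edges from $(i,j-1)$ to $(i,j)$, of length $B$;
\item vertical edges from $(i-1,j)$ to $(i,j)$, of length $B-2j$; and
\item if $z_{ij}=1$, a diagonal edge from $(i-1,j-1)$ to $(i,j)$, of length $2B-2j-1$.
\end{itemize}
The terminals are $x_i=(i-1,0)$ and $y_j=(\kappa,j)$, for $1\le i,j\le\kappa$.

\begin{claim}
Let $r=\kappa-i+1$ and $\ell_{ij}=jB+r(B-2j)\le6\kappa^2$. Then $\dist_{G_z}(x_i,y_j)=\ell_{ij}-z_{ij}$.
\end{claim}
\begin{proof}
This length is attained by following row $i-1$ and then column $j$, using the diagonal at the corner if it is present.

For the converse, count a diagonal between columns $c-1$ and $c$ as one horizontal step, plus one vertical step in column $c$ with a discount of $1$. Every step costs at least $1$. Any $x_i$-$y_j$ path has at least $r$ vertical steps. Let $j+g$ be the largest column it visits, and let $g'=\max\{g,1\}$.

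If the path has more than $j$ horizontal steps, then it has at least $j+2g'$. Its length is then at least $\ell_{ij}+2g'B-r(2g+1)>\ell_{ij}$.

Otherwise, it has exactly $j$ horizontal steps, all to the right. Its vertical steps in columns before $j$ cost at least $B-2j+1$ each. Those in column $j$ cost $B-2j$, and at most one of them is discounted. So its length is below $\ell_{ij}$ only if it has exactly $r$ vertical steps, all in column $j$, and one is discounted. The diagonal it uses is then the one for $z_{ij}$, and its length is $\ell_{ij}-1$.
\end{proof}

Suppose a graph with at most $m\le\kappa^2$ edges preserves all $x_i$-$y_j$ distances within a factor of $1+\eps$. Its additive error on them is less than $1/4$. Delete its edges longer than $7\kappa^2$, and round the other lengths up to multiples of $1/(4\kappa^2)$. The error stays below $1/2$, so the rounded graph determines $z$. There are only $2^{O(m\log\kappa)}$ rounded graphs. Hence, for some $z$, every such graph has $\Omega(\kappa^2/\log\kappa)$ edges.

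Take $\lfloor k/(2\kappa)\rfloor$ copies of this $G_z$, link them in a row by very long edges, and add pendant terminals to bring the total to $k$. In any $(1+\eps)$-emulator, the shortest $x_i$-$y_j$ paths belonging to different copies are vertex-disjoint, since otherwise two copies would be too close. Each copy therefore accounts for $\Omega(\kappa^2/\log\kappa)$ edges. The total is $\Omega(k\kappa/\log\kappa)$, which proves Theorem~\ref{thm:lower}.\qed

\medskip
The same graphs show that the exponent in Theorem~\ref{thm:trees} is optimal. Pruning the trees of a cover to $O(k)$ edges each and gluing them at the terminals gives an emulator, so $\Omega(\eps^{-1/2}/\log(1/\eps))$ trees are needed. The labels of the $2\kappa$ terminals of $G_z$ determine the $\kappa^2$ bits of $z$, so for some $z$ a label has $\Omega(\eps^{-1/2})$ bits.

\end{document}
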